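\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\kA}{\mathcal A}
\newcommand{\kJ}{\mathcal J}
\newcommand{\kM}{\mathcal M}
\newcommand{\kO}{\mathcal O}
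\newcommand{\kP}{\mathcal P}
\newcommand{\kQ}{\mathcal Q}
\newcommand{\kR}{\mathcal R}
\newcommand{\hh}{\mathfrak h}

\title[Fourier--Mukai partners of abelian fibrations]{Fourier--Mukai partners and Chow motives of varieties fibred in abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 2002 Kawamata conjectured that a smooth complex projective variety has only finitely many Fourier--Mukai partners, and in 2005 Orlov conjectured that all of them have the same rational Chow motive. The first conjecture fails for certain rational threefolds, but it remains open for minimal varieties.

We prove Kawamata's conjecture for all smooth minimal varieties whose general Iitaka fibre is an abelian variety. There is no restriction on the dimensions or on the singular fibres. In particular, the conjecture holds for all smooth minimal varieties of maximal Albanese dimension. We also prove Orlov's conjecture, in a form compatible with the intersection product, for a class of \'etale quotients of abelian schemes. This class contains every smooth projective variety with finite Albanese morphism.
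\end{abstract}

\maketitle

\section{Introduction}

Mukai's discovery that an abelian variety and its dual have equivalent derived categories \cite{Mukai81} raised the question of how much of a variety is determined by its derived category. Two smooth complex projective varieties with equivalent derived categories are called \emph{Fourier--Mukai partners}. By a theorem of Bondal and Orlov \cite{BO}, a variety with ample canonical or anticanonical bundle is its own only partner. For other varieties, the following two conjectures express the expectation that partners are few and closely related.
\begin{itemize}
\item[(K)] Up to isomorphism, a variety has only finitely many Fourier--Mukai partners (Kawamata \cite{Ka02}).
\item[(O)] Fourier--Mukai partners have isomorphic Chow motives with rational coefficients (Orlov \cite{Or05}).
\end{itemize}
The set of partners is always countable \cite{AT}. Lesieutre \cite{Les} showed that it can be infinite for a blow-up of $\mathbb P^3$. It is therefore natural to study (K) for \emph{minimal} varieties, that is, for those with nef canonical class.

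We now describe the setting of this paper. We say that a smooth projective variety $X$ has an \emph{abelian canonical fibration} if $K_X$ is semiample and the general fibre of the morphism
$$
f\colon X \longrightarrow S = \Proj \bigoplus_{m \ge 0} H^0(X, mK_X)
$$
is an abelian variety. Abelian varieties and minimal surfaces of Kodaira dimension one are the simplest examples. Every minimal variety of \emph{maximal Albanese dimension} (meaning that its Albanese morphism is generically finite onto the image) is of this kind.

The fibration $f$ need not be flat or isotrivial, and it need not have a rational section. We single out one case in which its fibres do not degenerate. We call $X$ a \emph{Seifert variety} if $X = \kA/G$, where $\kA \to W$ is an abelian scheme over a smooth projective variety, $\omega_{\kA}$ is the pull-back of an ample line bundle on $W$, and $G$ is a finite group acting freely on $\kA$ and faithfully on $W$.

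\smallskip
\noindent
We prove the following statements.
\begin{itemize}
\item Conjecture (K) holds for every variety with an abelian canonical fibration. In particular, it holds for every minimal variety of maximal Albanese dimension; see Theorem \ref{T:Finite}.
\item A torsor under an abelian variety over a complex function field has only finitely many partners over that field; see Theorem \ref{T:Torsors}.
\item Conjecture (O) holds for Seifert varieties. More precisely, every partner $Y$ of a Seifert variety $X$ is again a Seifert variety, and the motives of $X$ and $Y$ are isomorphic as algebras; see Theorem \ref{T:Motives}.
\item Both conjectures hold for all varieties with finite Albanese morphism, for instance for all smooth subvarieties of abelian varieties; see Corollary \ref{C:Albanese}.
\end{itemize}

Conjecture (K) was proved for surfaces by Bridgeland and Maciocia \cite{BM} and Kawamata \cite{Ka02}. For abelian varieties it follows from the work of Orlov \cite{Or02} and of Huybrechts and Nieper-Wi{\ss}kirchen \cite{HNW}; see also \cite{Fav}. For minimal varieties of general type it follows from \cite{Ka02} and \cite{BCHM}. Theorem \ref{T:Finite} contains the last two cases as its extremes, and it extends the case of minimal elliptic surfaces of Kodaira dimension one to bases and fibres of any dimension.

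The idea of studying an equivalence along the canonical fibration is due to Toda \cite{Toda}, and we use it in the form given by Lieblich and Olsson \cite{LO}. Derived equivalences of torsors were investigated in \cite{AKW, AAFH}. Derived invariants of irregular varieties were found in \cite{CL, CLP}, and Yoshida \cite{Yo} recently computed the entropy of the autoequivalences of varieties with finite Albanese morphism.

Orlov \cite{Or05} proved (O) when the support of the kernel has the same dimension as the variety. This condition fails for the transforms along abelian fibres which concern us here. The conjecture is also known for abelian varieties, whose partners are isogenous to them, and for K3 surfaces \cite{Huy18}. For hyperk\"ahler varieties there are results on homological motives \cite{MSY, Abuaf}. Multiplicative versions of (O) were proposed by Fu and Vial \cite{FV}. They cannot hold for all varieties, since there are derived equivalent Calabi--Yau threefolds whose motives are not isomorphic as algebras \cite{Conj}.

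The text is organized as follows. Section \ref{S:Torsors} begins with the known description of equivalences between abelian varieties and then treats torsors. The main point is that a single finite extension of the ground field splits all partners of a given torsor. In Section \ref{S:Canonical} we pass from an equivalence of varieties to an equivalence of their generic fibres.

In Section \ref{S:Finite} we show that a generic fibre has only finitely many smooth minimal models, which completes the proof of Theorem \ref{T:Finite}.

Seifert varieties are discussed in Section \ref{S:Seifert} and their partners in Section \ref{S:Motives}. A partner is birational to a quotient of an abelian scheme, and the difficulty is to show that the group acts freely. We obtain this by comparing total Betti numbers through the McKay correspondence.

\smallskip
\noindent
\emph{List of notation}.
\begin{itemize}
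\item Varieties are geometrically integral, and they are defined over $\CC$ unless another field is named. A \emph{function field} $k$ is a finitely generated extension of $\CC$, possibly $\CC$ itself. Its algebraic closure $\bar k$ is isomorphic to $\CC$ as an abstract field.
\item $D(T)$ is the bounded derived category of coherent sheaves on $T$. For smooth projective $k$-varieties $T$ and $T'$, an \emph{equivalence} $D(T) \to D(T')$ is a Fourier--Mukai functor whose kernel on $T \times_k T'$ has an inverse under convolution. If there is one, $T$ and $T'$ are \emph{partners}. This notion is stable under field extensions. By Orlov's representability theorem \cite[Theorem 5.14]{Huy}, it agrees over $\CC$ with that of a $\CC$-linear exact equivalence.
\item For an abelian variety $A$ we write $\widehat A$ for its dual, $A[N]$ for its $N$-torsion and $t_a$ for the translation by $a$. We put $R_A = A \times \widehat A$. For a line bundle $L$ on $A$ or on an $A$-torsor we put $\varphi_L(a) = t_a^*L \otimes L^{-1}$.
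\item $\hh(X)$ is the Chow motive of $X$ with rational coefficients. It is contravariant in $X$, and the diagonal makes it an algebra.
\end{itemize}

\section{Fourier--Mukai transforms on abelian varieties and their torsors}\label{S:Torsors}

A point $r = (a, \alpha)$ of $R_A$ defines the autoequivalence $\tau_r = \alpha \otimes t_{a*}(-)$ of $D(A)$. We first recall what is known over an algebraically closed field.

\begin{theorem}\label{T:Known}
Let $A$ be an abelian variety over $\bar k$ and let $\Phi\colon D(A) \to D(A')$ be an equivalence.
\begin{enumerate}
\item $A'$ is an abelian variety.
\item There is a unique isomorphism of abelian varieties $\phi_\Phi\colon R_A \to R_{A'}$ such that $\Phi \circ \tau_r \cong \tau_{\phi_\Phi(r)} \circ \Phi$ for all $r \in R_A(\bar k)$.
\item On the group of autoequivalences of $D(A)$, the map $\Phi \mapsto \phi_\Phi$ is a homomorphism. Its kernel is generated by the shift and the functors $\tau_r$. Its image is
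$$
U(A) = \left\{ \phi = \begin{pmatrix} a & b \\ c & d \end{pmatrix} \in \Aut(R_A) \;\middle|\; \phi^{-1} = \begin{pmatrix} \hat d & -\hat b \\ -\hat c & \hat a \end{pmatrix} \right\}.
$$
\item For $y \in A'(\bar k)$, the object $\Phi^{-1}(\kO_y)$ is a shift of a translate of a sheaf $j_*L$. Here $j\colon C \to A$ is a homomorphism of abelian varieties with finite kernel and $L$ is a line bundle on $C$.
\end{enumerate}
\end{theorem}

Part (1) is proved in \cite{HNW}. Parts (2) and (3) are due to Orlov \cite{Or02} and Polishchuk \cite{Pol}; see also \cite[Sections 9.4 and 9.5]{Huy}. For (4), the object in question is a shift of a simple semi-homogeneous bundle on a translate of an abelian subvariety \cite{JO}. Such a bundle is the direct image of a line bundle under an isogeny \cite[Theorem 5.8]{Mukai78}.

For the rest of this section, $k$ is a function field, $A$ is an abelian variety over $k$ and $T$ is an $A$-torsor. By the Lang--N\'eron theorem \cite{LN}, the quotient of $A(k)$ by its maximal divisible subgroup is finitely generated. (This subgroup consists of the complex points of the $k/\CC$-trace of $A$.)

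\begin{lemma}\label{L:H1}
Let $\ell/k$ be a finite Galois extension with group $G$. Then $H^1(G, A(\ell))$ is finite. In other words, only finitely many $A$-torsors have a point over $\ell$.
\end{lemma}

\begin{proof}
Let $\Delta \subset A(\ell)$ be the maximal divisible subgroup and let $N = |G|$. The group $H^1(G, A(\ell)/\Delta)$ is finitely generated and killed by $N$, so it is finite. The group $H^1(G, \Delta)$ is killed by $N$ as well. Since $\Delta$ is divisible, it is therefore a quotient of the finite group $H^1(G, \Delta[N])$. The long exact cohomology sequence gives the result.
\end{proof}

The next observation is well known; compare \cite{AKW}.

\begin{lemma}\label{L:Isogenous}
Let $\Phi\colon D(T) \to D(T')$ be an equivalence over $k$. Then $T'$ is a torsor under an abelian variety $A'$, and $\phi_\Phi\colon R_A \to R_{A'}$ is defined over $k$. In particular, $A$ and $A'$ are isogenous over $k$.
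\end{lemma}

\begin{proof}
By Theorem \ref{T:Known}(1), $T'_{\bar k}$ is an abelian variety. Hence $T'$ is a torsor under its Albanese variety $A'$. The functors $\tau_r$ on $D(T_{\bar k})$ and $D(T'_{\bar k})$ do not depend on the choice of origins, so $\phi_\Phi$ is well defined. Conjugating its defining relation by $\sigma \in \Gal(\bar k/k)$ gives $\phi_\Phi(\sigma r) = \sigma \phi_\Phi(r)$. Thus $\phi_\Phi$ descends to $k$. It follows that $A^2$ and $(A')^2$ are isogenous over $k$. By Poincar\'e's reducibility theorem, so are $A$ and $A'$.
\end{proof}

\begin{theorem}\label{T:Torsors}
Up to $k$-isomorphism, the torsor $T$ has only finitely many partners over $k$.
\end{theorem}

\begin{proof}
Lenstra, Oort and Zarhin \cite{LOZ} proved that the abelian subvarieties of an abelian variety over any field fall into finitely many isomorphism classes over that field. By Lemma \ref{L:Isogenous}, each $A'$ embeds into $R_A$, so only finitely many $A'$ occur. For each of them, choose one $A'$-torsor which is a partner of $T$. All other such torsors are partners of the chosen one. It is therefore enough to show that only finitely many \emph{$A$-torsors} are partners of $T$.

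Let $U \subset U(A_{\bar k})$ be the subgroup of elements defined over $k$. It is the group of elements $\phi$ of the order $\End_k(R_A)$ which satisfy $\widetilde\phi \phi = 1$, where $\phi \mapsto \widetilde\phi$ is the anti-involution displayed in Theorem \ref{T:Known}(3). Hence $U$ is an arithmetic group, and so it is finitely generated \cite{BHC}. Each generator comes from an autoequivalence of $D(T_{\bar k})$, whose kernel and inverse kernel are defined over a finite extension of $k$. Consequently, there is a finite Galois extension $\ell/k$ with the following properties:
\begin{itemize}
\item $T$ has a point $t \in T(\ell)$;
\item every element of $U$ equals $\phi_\Psi$ for some autoequivalence $\Psi$ of $D(T_\ell)$.
\end{itemize}

Now let $T'$ be an $A$-torsor and let $\Phi\colon D(T) \to D(T')$ be an equivalence. Then $\phi_\Phi \in U$. Choose $\Psi$ over $\ell$ with $\phi_\Psi = \phi_\Phi$. By Theorem \ref{T:Known}(3), the functor $\Phi_\ell \circ \Psi^{-1}$ becomes over $\bar k$ the composition of an isomorphism $T_{\bar k} \to T'_{\bar k}$, a twist by a line bundle and a shift. The support of $\Phi_\ell \Psi^{-1}(\kO_t)$ is thus defined over $\ell$ and consists of a single geometric point. Hence $T'(\ell) \ne \emptyset$. Since $\ell$ does not depend on $T'$, Lemma \ref{L:H1} finishes the proof.
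\end{proof}

\begin{remark}
The existence of a rational point on a torsor is not a derived invariant over a general field \cite{AAFH}. This is why we had to take $\ell$ larger than a splitting field of $T$. In Section \ref{S:Motives} we shall need to control the ramification of such an extension, and the next result serves this purpose.
\end{remark}

\begin{proposition}\label{P:Torsion}
Every partner $T'$ of the abelian variety $A$ has a point over $k(A[N])$ for some $N \ge 1$.
\end{proposition}

\begin{proof}
Let $k_\infty$ be the union of the fields $k(A[N])$ and let $\Phi\colon D(A) \to D(T')$ be an equivalence. For $y \in T'(\bar k)$ put $E_y = \Phi^{-1}(\kO_y)$. The map which sends $y$ to the isomorphism class of $E_y$ is injective and Galois equivariant. So it suffices to find $y$ such that the class of $E_y$ is fixed by $\Gal(\bar k/k_\infty)$.

By Theorem \ref{T:Known}(2), the functors $\tau_r$ permute the objects $E_y$. By Theorem \ref{T:Known}(4), we may therefore choose $y$ so that $E_y$ is a shift of $j_*L$, with $j\colon C \to A_{\bar k}$ a homomorphism with finite kernel. The dual of $j$ is surjective, and every algebraic equivalence class on $C$ contains a symmetric line bundle. After a twist we may thus assume that $L$ is symmetric.

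The image $j(C)$ is the closure of its torsion points, so it is defined over $k_\infty$. The variety $C$ is the quotient of $j(C)$ by a finite subgroup, in such a way that $j$ is induced by multiplication by an integer. Hence $C$ and $j$ are defined over $k_\infty$, and all torsion points of $C$ are rational over $k_\infty$.

Let $\sigma \in \Gal(\bar k/k_\infty)$. It acts trivially on the Tate modules of $C$ and on the roots of unity, hence on $\NS(C_{\bar k})$. So $\beta = \sigma^*L \otimes L^{-1}$ is a symmetric element of $\widehat C$, that is, $\beta \in \widehat C[2]$. Following Mumford \cite[\S 2]{Mum}, for $x \in C[2]$ let $e_*^L(x) = \pm 1$ be the scalar by which the normalized isomorphism $L \to [-1]^*L$ acts on the fibre at $x$. These signs are multiplicative in $L$. They agree for $L$ and $\sigma^*L$, because $\sigma$ fixes $C[2]$. Hence $e_*^\beta = 1$. But $e_*^\beta(x)$ is the Weil pairing of $x$ and $\beta$, so $\beta$ is trivial. Therefore $\sigma^*E_y \cong E_y$.
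\end{proof}

\section{Derived equivalences and the canonical fibration}\label{S:Canonical}

Let $X$ be a smooth projective variety with semiample canonical class. Its canonical fibration $f\colon X \to S$ has connected fibres and a normal base, and $K_X$ is $\QQ$-linearly equivalent to the pull-back of an ample $\QQ$-divisor on $S$. Put $k = \CC(S)$. The fibration is abelian if and only if its generic fibre $X_k$ is a torsor under an abelian variety over $k$. The base and the fibres are allowed to have dimension zero.

\begin{lemma}\label{L:Examples}
Let $X$ be a smooth projective variety with $K_X$ nef and $\kappa(X) \ge 0$. Suppose that the general fibre of its Iitaka fibration is birational to an abelian variety. Then $X$ has an abelian canonical fibration. This applies to every minimal variety of maximal Albanese dimension.
\end{lemma}

\begin{proof}
By a theorem of Lai \cite{Lai}, a nef canonical divisor is semiample as soon as the general Iitaka fibre has a good minimal model. A general fibre $F$ of $f$ then has torsion canonical class, and its Albanese morphism is birational. The ramification divisor of this morphism is effective and numerically trivial. Hence it is zero, and $F$ is an abelian variety.

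If $X$ has maximal Albanese dimension, then $\kappa(X) \ge 0$, and a very general Iitaka fibre has maximal Albanese dimension and Kodaira dimension zero. Such a variety is birational to an abelian variety \cite[Theorem 1]{Ka81}.
\end{proof}

Recall that an equivalence induces an isomorphism of canonical rings \cite[Proposition 6.1]{Huy}. The following result is the semiample case of \cite[Theorems 1.3 and 3.4]{LO}, which refine the work of Toda \cite{Toda}.

\begin{theorem}\label{T:LO}
Let $\kP$ be the kernel of an equivalence $D(X) \to D(Y)$, and assume that $K_X$ is semiample. Then $K_Y$ is semiample. Use the isomorphism of canonical rings to identify the base of the canonical fibration of $Y$ with $S$. Then there is a dense open subset $S^\circ \subset S$, with preimages $X^\circ \subset X$ and $Y^\circ \subset Y$, such that $\kP|_{X^\circ \times Y}$ is the direct image of an object $\kQ \in D(X^\circ \times_{S^\circ} Y^\circ)$.
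\end{theorem}

For the first assertion, note that by \cite[Theorem 3.4(a)]{LO} the support of $\kP$ does not meet the preimage of the stable base locus of $K_Y$, while it maps onto $Y$.

\begin{corollary}\label{C:Generic}
Suppose that $X$ has an abelian canonical fibration and that $Y$ is a partner of $X$. Then $Y$ has an abelian canonical fibration with base $S$, and the generic fibres $X_k$ and $Y_k$ are partners over $k$.
\end{corollary}

\begin{proof}
Shrink $S^\circ$ so that it is smooth and both fibrations are smooth over it. The inverse kernel $\kP'$ is the derived dual of $\kP$, up to a twist and a shift. By Grothendieck duality, its restriction to $Y^\circ \times X^\circ$ is the direct image of an object $\kQ'$ on the fibre product.

The subvarieties $(X^\circ \times_{S^\circ} Y^\circ) \times X^\circ$ and $X^\circ \times (Y^\circ \times_{S^\circ} X^\circ)$ of $X^\circ \times Y^\circ \times X^\circ$ meet transversally. Hence the convolution of $\kP$ and $\kP'$, restricted to $X^\circ \times X^\circ$, is the direct image of the convolution of $\kQ$ and $\kQ'$ relative to $S^\circ$. The direct image under a closed immersion is exact and fully faithful on sheaves. So the relative convolution is the structure sheaf of the diagonal. The same holds in the opposite order. Restricting to the generic point of $S$, we get an equivalence $D(X_k) \to D(Y_k)$. By Lemma \ref{L:Isogenous}, $Y_k$ is a torsor under an abelian variety.
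\end{proof}

\section{Minimal models and finiteness of Fourier--Mukai partners}\label{S:Finite}

In this section $f\colon X \to S$ is an abelian canonical fibration, $k = \CC(S)$, and $T = X_k$ is a torsor under $A$. We want to show that $T$ has only finitely many smooth minimal models over $S$.

Statements of this type belong to the relative cone conjecture. The use of translations goes back to Kawamata \cite{Ka97}, and general results which reduce the problem to the generic fibre can be found in \cite{LZ, Li, Fau}. We do not claim Proposition \ref{P:Models} as new, but we give a direct proof of the form that we need.

A birational map between smooth projective varieties with nef canonical classes is an isomorphism in codimension one \cite[Theorem 3.52]{KM}. It therefore identifies their Picard groups and their second cohomology groups, and it preserves numerical equivalence of divisors. In particular, the group $\Aut_k(T)$ of automorphisms of the $k$-variety $T$ acts on the divisors of $X$ by strict transform.

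\begin{lemma}\label{L:Reduction}
There are base point free line bundles $L_1, \dots, L_s$ on $T$ with the following property. For every ample line bundle $L$ on $T$ there is $g \in \Aut_k(T)$ such that the class of $g^*L$ in $\NS(T_{\bar k})_\QQ$ lies in $\sum_i \QQ_{\ge 0} L_i$.
\end{lemma}

\begin{proof}
Fix a polarization $\lambda$ of $A$, with Rosati involution $\dagger$ on $E = \End_k(A)_\QQ$. The map $L \mapsto \lambda^{-1}\varphi_L$ identifies the Galois invariant part of $\NS(T_{\bar k})_\QQ$ with the symmetric elements of $E$. Ample classes correspond to points of the cone $\mathcal C$ of positive definite symmetric elements of $E_\RR$. An element $u$ of $\Gamma = \End_k(A)^\times$ acts by $x \mapsto u^\dagger x u$.

The cone $\mathcal C$ is homogeneous and self-adjoint, and $\Gamma$ acts on it through an arithmetic subgroup of its automorphism group. By the reduction theory of \cite[Chapter II]{AMRT}, there is a cone $\Pi$, generated by finitely many rational points of $\overline{\mathcal C}$, whose $\Gamma$-translates cover $\mathcal C$. This is the argument of Prendergast-Smith \cite{PS}. It uses only that $\End_k(A)$ is an order in an algebra with a positive involution.

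An element of $\Gamma$ which fixes the class of $T$ in $H^1(k, A)$ is the linear part of an automorphism of $T$. Choose a finite Galois extension $\ell/k$ which splits $T$. The $\Gamma$-orbit of the class of $T$ lies in $H^1(\Gal(\ell/k), A(\ell))$, which is finite by Lemma \ref{L:H1}. Thus the image of $\Aut_k(T)$ has finite index in $\Gamma$. Replacing $\Pi$ by the sum of finitely many of its translates, we may assume that its translates under $\Aut_k(T)$ cover $\mathcal C$.

The generators of $\Pi$ are Galois invariant nef classes, and we may take them integral. A nef line bundle on $T_{\bar k}$ is algebraically equivalent to an effective divisor \cite[Section 3.3]{BL}. The sum of the Galois conjugates of this divisor is defined over $k$, its class is a positive multiple of the given one, and its double is base point free. This gives the bundles $L_i$.
\end{proof}

\begin{lemma}\label{L:Cone}
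There are divisors $D_1, \dots, D_r$ on $X$, with base point free restrictions to $T$, which have the following property. If $D$ is a divisor on $X$ and $D|_T$ is ample, then for some $g \in \Aut_k(T)$ the divisor $g^*D$ is numerically equivalent to an element of $\sum_i \QQ_{\ge 0} D_i$.
\end{lemma}

\begin{proof}
We write Picard groups additively. Let $M$ be the quotient of $\Pic(T)$ by the image of $\Pic^0(X)$. The restriction $\NS(X) \to M$ is surjective, and its kernel is generated by the classes of vertical divisors. In particular, $M$ is finitely generated.

For $L \in \Pic(T)$, the map $\varphi_L\colon A(k) \to \Pic(T)$ is a homomorphism. It is additive in $L$ and depends only on the class of $L$ in $\NS(T_{\bar k})$. All this can be checked in $\Pic(T_{\bar k})$, which contains $\Pic(T)$. The induced map $A(k) \to M$ kills the maximal divisible subgroup. Choose $a_1, \dots, a_p \in A(k)$ which generate $A(k)$ modulo this subgroup. For $I \subset \{1, \dots, p\}$ put $a_I = \sum_{j \in I} a_j$.

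We take for $D_1, \dots, D_r$ the following divisors:
\begin{itemize}
\item one extension to $X$ of each bundle $t_{a_I}^*L_i$, with $L_i$ as in Lemma \ref{L:Reduction};
\item finitely many vertical divisors which generate the kernel of $\NS(X) \to M$, together with their negatives.
\end{itemize}
It remains to show that every ample $L$ can be moved by $\Aut_k(T)$ into the cone in $M_\QQ$ generated by the $t_{a_I}^*L_i$.

By Lemma \ref{L:Reduction}, we may assume that $L$ and $\sum h_i L_i$ have the same class in $\NS(T_{\bar k})_\QQ$, where $h_i \in \QQ_{\ge 0}$. A positive multiple of their difference is then a point of $\widehat A(k)$. Since $\varphi_L\colon A \to \widehat A$ is an isogeny over $k$, a further multiple lies in $\varphi_L(A(k))$. Hence
$$
L = \sum_i h_i L_i + \sum_j x_j \varphi_L(a_j) \quad \text{in } M_\QQ, \qquad x_j \in \QQ.
$$
Pulling $L$ back by $t_{a_j}$ increases $x_j$ by one and does not change $\varphi_L$. So we may assume that $0 \le x_j \le 1$ for all $j$. Put $c_I = \prod_{j \in I} x_j \prod_{j \notin I} (1 - x_j)$. Then $c_I \ge 0$, $\sum_I c_I = 1$ and $\sum_{I \ni j} c_I = x_j$. Since $\varphi_L = \sum h_i \varphi_{L_i}$, we obtain
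$$
L = \sum_{i, I} h_i c_I \bigl(L_i + \varphi_{L_i}(a_I)\bigr) = \sum_{i, I} h_i c_I \, t_{a_I}^*L_i \quad \text{in } M_\QQ. \qedhere
$$
\end{proof}

We need the following theorem of Hacon and Xu \cite[Theorem 1.1]{HX}.

\begin{theorem}\label{T:HX}
Let $P \to S$ be a projective morphism of normal quasi-projective varieties, and let $(P, \Delta)$ be a dlt pair with $\Delta$ a $\QQ$-divisor. Suppose that the pair has a good minimal model over a dense open subset $S^\circ \subset S$, and that every stratum of $\lfloor \Delta \rfloor$ meets the preimage of $S^\circ$. Then $(P, \Delta)$ has a good minimal model over $S$.
\end{theorem}

\begin{lemma}\label{L:FG}
Let $D_1, \dots, D_r$ be divisors on $X$ whose restrictions to $T$ are base point free. Then the $\kO_S$-algebra
$$
\kR = \bigoplus_{n \in \ZZ_{\ge 0}^r} \kR_n, \qquad \kR_n = f_* \kO_X(n_1 D_1 + \dots + n_r D_r),
$$
is finitely generated.
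\end{lemma}

\begin{proof}
We pass to a projective bundle, as in \cite[Corollary 1.1.9]{BCHM}. By adding zero divisors to the list, we may assume that $r \ge 2$. Let
$$
P = \Proj_X \Sym\bigl(\kO_X(D_1) \oplus \dots \oplus \kO_X(D_r)\bigr),
$$
let $\xi$ be its tautological divisor and let $q\colon P \to S$ be the projection. Then $\kR = \bigoplus_{m \ge 0} q_*\kO_P(m\xi)$. The union $Z$ of the $r$ coordinate hyperplanes in $P$ is a simple normal crossing divisor, all of whose strata dominate $S$. Moreover, $K_P + Z$ is linearly equivalent to the pull-back of $K_X$. So it is $\QQ$-linearly trivial over $S$.

There is a dense open subset $S^\circ \subset S$ over which all $\kO_X(D_i)$ are relatively globally generated. For a sufficiently ample divisor $H$ on $S$, the system $|\xi + q^*H|$ then has no base points over $S^\circ$. A general member $F$ of it contains no stratum of $Z$. Hence for small rational $\varepsilon > 0$ the pair $(P, Z + \varepsilon F)$ is dlt and $\lfloor Z + \varepsilon F \rfloor = Z$. We have
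$$
K_P + Z + \varepsilon F \sim_{\QQ, S} \varepsilon \xi,
$$
and this divisor is relatively semiample over $S^\circ$. By Theorem \ref{T:HX}, the pair has a good minimal model over $S$. Its relative log canonical algebra is therefore finitely generated, and so is a Veronese subalgebra of $\bigoplus_m q_*\kO_P(m\xi)$. As $\kR$ is a sheaf of integral domains with coherent graded pieces, it is finitely generated as well.
\end{proof}

\begin{proposition}\label{P:Models}
Up to isomorphism, there are only finitely many smooth projective varieties $Y$ with $K_Y$ nef which admit a morphism to $S$ with generic fibre $k$-isomorphic to $T$.
\end{proposition}

\begin{proof}
Fix $D_1, \dots, D_r$ as in Lemma \ref{L:Cone}, and let $\kR$ be the corresponding algebra. An isomorphism $T \cong Y_k$ gives a birational map $\psi\colon X \dashrightarrow Y$ over $S$, which is an isomorphism in codimension one. Apply Lemma \ref{L:Cone} to the strict transform of an ample divisor of $Y$. After composing $\psi$ with an automorphism of $T$, we find $n \in \ZZ_{\ge 0}^r$ such that $\psi_*(\sum n_i D_i)$ is numerically equivalent to an ample divisor. This divisor is then ample itself, and therefore
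\begin{equation}\label{E:Proj}
Y \cong \Proj_S \bigoplus_{m \ge 0} \kR_{mn}.
\end{equation}

By Lemma \ref{L:FG}, the algebra $\kR$ is generated by finitely many of its graded pieces, say $\kR_{w_1}, \dots, \kR_{w_e}$. The torus $\mathbb G_m^r$ acts on $\Spec_S \kR$, and the right-hand side of \eqref{E:Proj} is the good quotient of the open set of points which are semistable for the character $n$. A point $z$ belongs to this set if and only if $n$ lies in the cone generated by those $w_i$ for which $\kR_{w_i}$ does not vanish at $z$. So the set depends only on which of the cones generated by subsets of $\{w_1, \dots, w_e\}$ contain $n$. There are finitely many such open sets, and hence finitely many quotients.
\end{proof}

\begin{theorem}\label{T:Finite}
Let $X$ be a smooth complex projective variety with an abelian canonical fibration, for instance a minimal variety of maximal Albanese dimension. Then $X$ has only finitely many Fourier--Mukai partners up to isomorphism.
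\end{theorem}

\begin{proof}
Choose an equivalence $D(X) \to D(Y)$ for every partner $Y$. By Corollary \ref{C:Generic}, it makes $S$ the base of an abelian canonical fibration of $Y$, whose generic fibre $Y_k$ is a partner of $X_k$. By Theorem \ref{T:Torsors}, the varieties $Y_k$ fall into finitely many $k$-isomorphism classes. Choose one partner $Y_0$ for each class. Proposition \ref{P:Models}, applied to $Y_0 \to S$, shows that only finitely many $Y$ have their generic fibre in this class. The case of maximal Albanese dimension is covered by Lemma \ref{L:Examples}.
\end{proof}

\section{Seifert varieties and finite Albanese morphisms}\label{S:Seifert}

\begin{definition}
A \emph{Seifert datum} $(\kA, W, G)$ consists of an abelian scheme $p\colon \kA \to W$ over a smooth projective variety and a finite group $G$ acting on $\kA$ and on $W$, subject to the following conditions.
\begin{itemize}
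\item The morphism $p$ is equivariant. The zero section need not be preserved.
\item The action is free on $\kA$ and faithful on $W$.
\item $\omega_{\kA} \cong p^*\kM$ for an ample line bundle $\kM$ on $W$.
\end{itemize}
The quotient $X = \kA/G$ is called a \emph{Seifert variety}.
\end{definition}

The bundle $\kM = p_*\omega_{\kA}$ is $G$-linearized, and $H^0(X, mK_X) = H^0(W, \kM^m)^G$. Hence $X$ has an abelian canonical fibration with base $S = W/G$. The field $\ell = \CC(W)$ is a Galois extension of $k = \CC(S)$ with group $G$. The generic fibre of $p$ is $X_k \times_k \ell$, and $G$ acts on it through the second factor.

\begin{example}
Every abelian scheme over a smooth projective variety with ample canonical bundle is a Seifert variety, because its Hodge bundle is nef. The dual abelian scheme is a partner of it, with the relative Poincar\'e bundle as the kernel.
\end{example}

We shall use the following standard extension property several times.

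\begin{lemma}\label{L:Extend}
Let $V \to S$ and $Z \to S$ be morphisms of projective varieties. Suppose that $V$ is smooth and that the fibres of $Z \to S$ contain no rational curves. Then every rational map $V \dashrightarrow Z$ over $S$ is a morphism.
\end{lemma}

\begin{proof}
Resolve the map by a sequence of blow-ups with smooth centres. The non-trivial fibres of the last blow-up are projective spaces which are mapped into fibres of $Z \to S$. They are therefore contracted, and the last blow-up is unnecessary. We conclude by induction.
\end{proof}

The next statement is a form of Kawamata's structure theorem for finite covers of subvarieties of abelian varieties \cite[Theorem 13]{Ka81}. We include a proof because we need the action on the base to be faithful.

\begin{proposition}\label{P:Albanese}
Let $X$ be a smooth projective variety with finite Albanese morphism. Then $X$ has a Seifert datum $(B \times W, W, G)$, where $B$ is a complex abelian variety and $X_k$ is a torsor under $B_k$. Moreover, $S = W/G$ admits a finite morphism to an abelian variety.
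\end{proposition}

\begin{proof}
The variety $X$ contains no rational curves, so $K_X$ is nef by the cone theorem. By Lemma \ref{L:Examples}, $X_k$ is a torsor under an abelian variety $A$. The Albanese morphism induces a homomorphism $A \to \Alb(X)_k$ with finite kernel. Its image is the closure of a set of torsion points, so it is defined over $\CC$. Since $A$ is a quotient of this image by a finite subgroup, we have $A = B_k$, and the homomorphism comes from some $\iota\colon B \to \Alb(X)$ over $\CC$. By Lemma \ref{L:Extend}, the action on $X_k$ extends to a faithful action of $B$ on $X$. The Albanese morphism is equivariant with respect to $\iota$.

By Poincar\'e's reducibility theorem, there is an equivariant morphism $X \to B/G$ for some finite subgroup $G \subset B$. The base of its Stein factorization is again a single $B$-orbit, so we may assume that the fibres are connected. The morphism is smooth by homogeneity. Let $W$ be its fibre over the origin. Then $X = (B \times W)/G$, and $G$ acts freely on $B \times W$. An element of $G$ which acts trivially on $W$ acts trivially on $X = B \cdot W$. So $G$ acts faithfully on $W$.

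We have $\kappa(W) = \kappa(X) = \dim X - \dim B = \dim W$. Write $K_W \sim_\QQ H + E$ with $H$ ample and $E$ effective. For small $\varepsilon > 0$ the pair $(W, \varepsilon E)$ is klt. As $W$ has no rational curves, $K_W + \varepsilon E$ is nef by the cone theorem. Hence $(1 + \varepsilon)K_W$ is ample, and we have a Seifert datum.

The fibres of $X \to S$ are the $B$-orbits, so $X \to \Alb(X)/\iota(B)$ factors through $S$. Each fibre of the latter morphism has dimension at most $\dim B$ and thus consists of finitely many orbits. Therefore $S \to \Alb(X)/\iota(B)$ is finite.
\end{proof}

\section{Chow motives of the partners of a Seifert variety}\label{S:Motives}

We recall two results. The first is a consequence of the decomposition of Deninger and Murre \cite{DM}: for an abelian scheme $\kA$ over a smooth projective base, $\hh(\kA)$ is a finite direct sum of motives on which $[N]^*$ acts by powers of $N$. Hence every isogeny of such abelian schemes induces an isomorphism of motives, and in particular of rational cohomology groups.

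The second is the McKay correspondence in the following form. It is a special case of the invariance of orbifold cohomology under K-equivalence, proved by Yasuda \cite{Ya} (applied to $Y$ and the stack $[Z/G]$); see also Batyrev \cite{Ba}.

\begin{theorem}\label{T:McKay}
Let $V$, $Y$ and $Z$ be smooth projective varieties, and let a finite group $G$ act faithfully on $V$ and on $Z$. Let $V \to Z$ be an equivariant birational morphism, and let $V \to Y$ be an invariant morphism such that $V/G \to Y$ is birational. If the ramification divisors $K_{V/Z}$ and $K_{V/Y}$ are equal, then
$$
\dim H^*(Y, \QQ) = \sum_{[\gamma]} \dim H^*(Z^\gamma, \QQ)^{C(\gamma)}.
$$
Here the sum runs over the conjugacy classes of $G$, $Z^\gamma$ is the fixed locus of $\gamma$, and $C(\gamma)$ is its centralizer.
\end{theorem}

\begin{theorem}\label{T:Motives}
Let $X$ be a Seifert variety and let $Y$ be a Fourier--Mukai partner of $X$.
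\begin{enumerate}
\item There are Seifert data $(\kA, W, G)$ for $X$ and $(\kA', W, G)$ for $Y$, with the same $G$-variety $W$, such that the abelian schemes $\kA$ and $\kA'$ are isogenous.
\item The motives $\hh(X)$ and $\hh(Y)$ are isomorphic as algebras. In particular, the graded Chow rings of $X$ and $Y$ with rational coefficients are isomorphic.
\end{enumerate}
\end{theorem}

\begin{proof}
Start with any Seifert datum $(\kA, W, G)$ for $X$, and keep the notation $S$, $k$ and $\ell$. By Corollary \ref{C:Generic} and Lemma \ref{L:Isogenous}, the generic fibres $T = X_k$ and $T' = Y_k$ are partners over $k$, and they are torsors under $k$-isogenous abelian varieties $A$ and $A'$. The zero section identifies $T_\ell$ with $A_\ell$, the generic fibre of $\kA$.

\smallskip
\noindent
\emph{Step 1. We may assume that $T'(\ell) \ne \emptyset$.} By Proposition \ref{P:Torsion}, applied over $\ell$, the torsor $T'$ has a point over $\ell_1 = \ell(A[N])$ for some $N$. This field is Galois over $k$, because $A$ is defined over $k$. The normalization $W_1$ of $W$ in $\ell_1$ is \'etale over $W$, because $\kA[N]$ is finite and \'etale over $W$. Hence $\kA \times_W W_1 \to X$ is an \'etale Galois covering with group $\Gal(\ell_1/k)$. This gives a new Seifert datum for $X$, and we replace the old one by it.

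\smallskip
\noindent
\emph{Step 2. Construction of $\kA'$.} The kernel of an isogeny $A_\ell \to A'_\ell$ extends to a finite \'etale subgroup scheme of $\kA$. Let $p'\colon \kA' \to W$ be the quotient. By means of a point of $T'(\ell)$, we identify its generic fibre with $T'_\ell$. By Lemma \ref{L:Extend}, the Galois action of $G$ on $T'_\ell$ extends to $\kA'$. It covers the action on $W$, so it is faithful. By construction, $\kA'/G$ is birational to $Y$ over $S$. We do not yet know that this action is free.

In the same way, the Galois action on $A_\ell = A \times_k \ell$ extends to a second action on $\kA$, which preserves the zero section. We write $\kJ$ for $\kA$ equipped with this action.

For $t_0 \in T(\ell)$, the morphism
$$
T \longrightarrow A, \qquad t \longmapsto \sum_{\gamma \in G} (t - \gamma t_0),
$$
is defined over $k$. We define $T' \to A'$ by the same formula and compose it with a $k$-isogeny $A' \to A$. After base change to $\ell$, Lemma \ref{L:Extend} extends these maps to $G$-equivariant morphisms over $W$,
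$$
\kA \stackrel{\mu}{\longrightarrow} \kJ \stackrel{\mu'}{\longleftarrow} \kA'.
$$
Each of them is an isogeny followed by the translation by a section. So they are finite and \'etale, and they induce $G$-equivariant isomorphisms of algebras $\hh(\kA) \cong \hh(\kJ) \cong \hh(\kA')$. Taking invariants, we obtain isomorphisms of algebras
\begin{equation}\label{E:Motives}
\hh(X) \cong \hh(\kA)^G \cong \hh(\kJ)^G \cong \hh(\kA')^G.
\end{equation}

\smallskip
\noindent
\emph{Step 3. Comparison of canonical divisors.} Since $\mu'$ is \'etale, we have $\omega_{\kA'} \cong p'^*\kM$. So the spaces of $m$-canonical forms on $\kA$, $\kJ$ and $\kA'$ all have dimension $h^0(W, \kM^m)$, and $\mu^*$ and $\mu'^*$ are $G$-equivariant isomorphisms between them. Together with the derived invariance of the canonical ring, this gives
$$
\dim H^0(\kA', mK_{\kA'})^G = h^0(X, mK_X) = h^0(Y, mK_Y).
$$
Pull-back along the dominant rational map $\kA' \dashrightarrow Y$ is an injection
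\begin{equation}\label{E:Forms}
H^0(Y, mK_Y) \longrightarrow H^0(\kA', mK_{\kA'})^G,
\end{equation}
and it is bijective by the equality of dimensions.

Take $m$ so divisible that neither of the two spaces in \eqref{E:Forms} has base points. This is possible because $K_Y$ is semiample and $\kM$ is ample. Choose an equivariant resolution $V \to \kA'$ of the map $\kA' \dashrightarrow Y$, and consider the subsheaf of $\omega_V^m$ generated by the forms \eqref{E:Forms}. Computed on $Y$, it equals $\omega_V^m(-mK_{V/Y})$. Computed on $\kA'$, it equals $\omega_V^m(-mK_{V/\kA'})$. Therefore
\begin{equation}\label{E:Crepant}
K_{V/Y} = K_{V/\kA'}.
\end{equation}

\smallskip
\noindent
\emph{Step 4. The action on $\kA'$ is free.} An equivalence induces an isomorphism of the total rational cohomology groups \cite[Proposition 5.33]{Huy}. Hence \eqref{E:Motives} implies
$$
\dim H^*(Y, \QQ) = \dim H^*(X, \QQ) = \dim H^*(\kA', \QQ)^G.
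$$
By \eqref{E:Crepant}, Theorem \ref{T:McKay} applies with $Z = \kA'$. The term of its formula with $\gamma = 1$ already equals the left-hand side, so all other terms vanish. A non-empty fixed locus would contribute at least the constant functions in $H^0$. Thus no $\gamma \ne 1$ has a fixed point, and $(\kA', W, G)$ is a Seifert datum.

\smallskip
\noindent
\emph{Step 5. Conclusion.} The variety $Y' = \kA'/G$ is smooth. A rational curve in a fibre of $Y' \to S$ would lift to the \'etale covering $\kA'$. As $W \to S$ is finite, the lift would lie in a fibre of $p'$, which is impossible. By Lemma \ref{L:Extend}, the birational map $Y \dashrightarrow Y'$ is a morphism. Since $K_{V/Y'} = K_{V/\kA'}$, formula \eqref{E:Crepant} gives $K_{Y/Y'} = 0$. So this morphism is \'etale and birational, that is, an isomorphism. This proves (1). It also shows that $\hh(Y) \cong \hh(\kA')^G$ as algebras, and (2) follows from \eqref{E:Motives}.
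\end{proof}

\begin{corollary}\label{C:Albanese}
Let $X$ be a smooth complex projective variety with finite Albanese morphism. Then $X$ has only finitely many Fourier--Mukai partners. Each partner $Y$ has a finite Albanese morphism, and $\hh(Y) \cong \hh(X)$ as algebras.
\end{corollary}

\begin{proof}
By Proposition \ref{P:Albanese}, both Theorem \ref{T:Finite} and Theorem \ref{T:Motives} apply. In the proof of the latter we have $A = B_k$. Hence $\kJ = B \times W$, with $G$ acting on the second factor only, and $\mu'$ induces a finite morphism $Y \to B \times S$. Since $S$ admits a finite morphism to an abelian variety, so does $Y$. The Albanese morphism of $Y$ is therefore finite.
\end{proof}

\begin{remark}
We do not prove (O) for all varieties covered by Theorem \ref{T:Finite}. For an arbitrary abelian canonical fibration, the generic fibres of two partners are still torsors under isogenous abelian varieties. However, singular fibres may contribute further summands to the motive, and our argument does not compare them. Likewise, both theorems use that the general fibre is an abelian variety and not merely an \'etale quotient of one.
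\end{remark}

\end{document}
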